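\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\tow}{tow}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Lip}{\mathrm{Lip}}
\providecommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Tower-type bounds for the removal of linear configurations]{Tower-type bounds for the removal of linear configurations, and a removal lemma for compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

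\begin{abstract}
We prove the removal lemma for an arbitrary system of linear equations, over the circle or a prime field, with $1/\delta$ a tower of height $O(\log(1/\epsilon))$. The previous bounds for general systems were of Ackermann type. We also prove a removal lemma for every closed subgroup of a product of $m$ compact groups, with $\delta$ depending only on $m$ and $\epsilon$.
\end{abstract}
\maketitle

\section{Introduction}

An arithmetic removal lemma says that if some sets contain at most a proportion $\delta$ of the solutions to a linear system, then all of these solutions can be destroyed by deleting a proportion $\epsilon$ of the group from each set. Two questions arise: how small must $\delta$ be, and which groups and systems are allowed? Green \cite{Green} proved the first such lemma, for one equation in a finite abelian group. Systems over finite fields were treated by Shapira \cite{Shapira} and by Kr\'al', Serra and Vena \cite{KSV2}, and from their result Candela and Sisask \cite{CS} derived a version for the circle $\T=\R/\Z$.

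To state it we need some notation. We write $\mu_G$ for the Haar probability measure on a compact Hausdorff group $G$, and $[m]=\{1,\ldots,m\}$. If $H$ is a closed subgroup of a product $G_1\times\cdots\times G_m$ of such groups, we put
\[
S_H(f_1,\ldots,f_m)=\int_H f_1(x_1)\cdots f_m(x_m)\ud\mu_H(x),
\]
identifying sets with their indicator functions. We call $(A_1,\ldots,A_m)$ \emph{$H$-free} if $A_1\times\cdots\times A_m$ does not meet $H$. The basic example is $H=\ker_G L=\{x\in G^m:Lx=0\}$, where $G$ is abelian and $L$ is an integer matrix.

\begin{theorem}[{\cite[Theorem 1.2]{CS}}]\label{thm:CS}
Let $L$ be an $r\times m$ integer matrix of rank $r$, let $H=\ker_\T L$, and let $\epsilon>0$. There is $\delta=\delta(L,\epsilon)>0$ such that, whenever Borel sets $A_i\subset\T$ satisfy $S_H(A_1,\ldots,A_m)\le\delta$, there are Borel sets $E_i$ of measure at most $\epsilon$ for which $(A_1\setminus E_1,\ldots,A_m\setminus E_m)$ is $H$-free.
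\end{theorem}

Later work has widened the class of groups. Building on \cite{KSV3}, Candela, Szegedy and Vena \cite{CSV} replaced $\T$ by any compact abelian group, provided that the $r\times r$ minors of $L$ are coprime, with $\delta$ depending on $L$ and $\epsilon$. Vena \cite{Vena} treated all subgroups of products of $m$ finite abelian groups, with $\delta$ depending on $m$ and $\epsilon$.

All of these results on systems rest on the hypergraph removal lemma \cite{Gowers,NRS,RS}. The resulting bounds for $1/\delta$ lie at a level of the Ackermann hierarchy that grows with the uniformity of the hypergraph, and they are iterated towers already for $3$-uniform hypergraphs. For hypergraph regularity such growth is necessary \cite{MS2}. More is known for a single equation, and for the special systems that can be encoded by graphs \cite{KSV1}. There Fox's bound for graph removal \cite{Fox} gives a tower of height $O(\log(1/\epsilon))$; see \cite[Section 4]{CF}.

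Our main result is that a bound of this shape holds for every system. Let $\tow(0)=1$ and $\tow(k+1)=2^{\tow(k)}$, and put $\tow(x)=\tow(\lceil x\rceil)$ for real $x>0$. We write $C_m$ for constants depending only on $m$.

\begin{theorem}\label{thm:circle}
Suppose that the entries of $L$ have absolute value at most $\ell$, where $\ell\ge1$, and let $0<\epsilon\le1/2$. Then Theorem \ref{thm:CS} holds with
\[
1/\delta=\tow\big(C_m\log(\ell/\epsilon)\big).
\]
\end{theorem}

We deduce this from a result over prime fields, in which the coefficients play no role.

\begin{theorem}\label{thm:prime}
Let $0<\epsilon\le1/2$, let $p$ be a prime, and let $V$ be a subspace of $\F_p^m$. If $A_1,\ldots,A_m\subset\F_p$ satisfy
\[
S_V(A_1,\ldots,A_m)\le 1/\tow\big(C_m\log(1/\epsilon)\big),
\]
then there are sets $E_i\subset\F_p$ of size at most $\epsilon p$ for which $(A_1\setminus E_1,\ldots,A_m\setminus E_m)$ is $V$-free.
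\end{theorem}

As far as we know, no bound of tower type was available even for the system defining four-term progressions.

Our third result concerns the class of groups. Let $m\ge2$, and let $\Omega=\Omega_1\times\cdots\times\Omega_m$ be a product of finite probability spaces. Call a subset of $\Omega$ an \emph{$i$-cylinder} if membership in it does not depend on the $i$th coordinate. Let $\Delta_m(\epsilon)$ be the largest number in $[0,1]$ with the following property: for any such $\Omega$ and any $i$-cylinders $B_i$ with $\PP(\bigcap_iB_i)<\Delta_m(\epsilon)$, there are $i$-cylinders $R_i$ with $\PP(R_i)\le\epsilon$ and $\bigcap_iB_i\subset\bigcup_iR_i$. The hypergraph removal lemma for simplices says that $\Delta_m(\epsilon)>0$. (See \cite[Section 2.1]{CSV} for this weighted form; the case $m=2$ is trivial.)

\begin{theorem}\label{thm:compact}
Let $m\ge2$ and $0<\epsilon\le1/2$. Let $H$ be a closed subgroup of a product of $m$ compact Hausdorff groups, not necessarily abelian, and let $G_i$ be its projection to the $i$th factor. If Borel sets $A_i\subset G_i$ satisfy
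\[
S_H(A_1,\ldots,A_m)\le\frac{\epsilon}{8m}\,\Delta_m\Big(\frac{\epsilon}{4m}\Big),
\]
then there are Borel sets $E_i\subset G_i$ with $\mu_{G_i}(E_i)\le\epsilon$ for which $(A_1\setminus E_1,\ldots,A_m\setminus E_m)$ is $H$-free.
\end{theorem}

The measure of $E_i$ in the whole $i$th factor is at most $\mu_{G_i}(E_i)$. Hence Theorem \ref{thm:compact} answers, for all matrices, the question about compact abelian groups posed at the end of \cite{CS}, and it contains the results of \cite{CSV,Vena} described above. Its bound is that of hypergraph removal. We show in Proposition \ref{prop:sharp} that this is forced: a bound that is uniform in the matrix on $\T$, or uniform in $n$ for a certain fixed matrix on $\T^n$, gives essentially the same bound for $\Delta_m$.

The proof of Theorem \ref{thm:prime} uses no hypergraphs. It follows Fox's entropy increment strategy \cite{Fox}, applied to partitions that come from Manners's quantitative inverse theorem for the Gowers norms \cite{Manners}. The main new ingredient is a kernel that spreads \emph{every} solution $x$ over a dense set of solutions $y$, in such a way that the distribution of $y_i$ is essentially determined by $x_i$.

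Section \ref{sec:orbits} collects what we need about nilmanifolds, and Section \ref{sec:kernel} constructs the kernel. The three theorems are proved in Section \ref{sec:proofs}; the proof of Theorem \ref{thm:compact} is short and can be read on its own. Section \ref{sec:remarks} contains Proposition \ref{prop:sharp} and some consequences.

\section{Periodic orbits on nilmanifolds}\label{sec:orbits}

Fix $m\ge2$. All implied constants may depend on $m$, and on nothing else. For real functions on $\F_p$ we write $\ip fg=\E_tf(t)g(t)$, and $L^q$ norms are taken with respect to the uniform probability measure.

\subsection{Conventions and quoted results}
We follow the conventions of \cite{GT}. A \emph{nilmanifold} $X=G/\Gamma$ is the quotient of a connected, simply connected nilpotent Lie group by a lattice. It comes with a filtration $G=G_{(0)}=G_{(1)}\ge G_{(2)}\ge\cdots\ge G_{(m+1)}=\{1\}$ and an adapted Mal'cev basis $(e_l)$ of $\log G$. It has \emph{complexity} at most $Q$ if the structure constants of this basis are rationals of height at most $Q$.

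The coordinate map $\psi$, defined by $g=\prod_l\exp(\psi_l(g)e_l)$, identifies $\Gamma$ with the integer points and Haar measure with Lebesgue measure. The unit cube is a fundamental domain, and we write $\mu_X$ for the invariant probability measure on $X$. The metric $d_G$ is the largest right-invariant metric with $d_G(g,1)\le\norm{\psi(g)}_\infty$, and $d_X$ is the quotient metric. The norm $\norm F_\Lip$ is the sum of $\norm F_\infty$ and the Lipschitz constant of $F$. A product of nilmanifolds is given the union of their bases, ordered according to the filtration. Its complexity is the largest complexity of a factor, and the projections to the factors are $1$-Lipschitz.

We shall use the following observation about Lie group homomorphisms $\phi:G'\to G$:
\begin{equation}\label{eq:lip}
\text{if the entries of $\mathrm d\phi$ are bounded by $B$, then $\phi$ is $(B\dim G')$-Lipschitz.}
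\end{equation}
Indeed, $d_G(\exp\xi,1)\le n\norm{\psi(\exp(\xi/n))}_\infty\to\norm\xi_\infty$ as $n\to\infty$. Hence $d_G(\phi(g),1)\le B\dim G'\,\norm{\psi'(g)}_\infty$, and \eqref{eq:lip} follows from the maximality of $d_{G'}$.

A \emph{horizontal character} is a continuous homomorphism $\chi:G\to\R$ with $\chi(\Gamma)\subset\Z$. Its size is $|\chi|=\max_l|\chi(\exp e_l)|$, and we also write $\chi$ for the induced map $X\to\T$. We call $Y=G'/\Gamma'$ an \emph{$R$-subnilmanifold} of $X$ if $G'$ is a closed connected subgroup of $G$ with the induced filtration, $\Gamma'=\Gamma\cap G'$, the complexity of $Y$ is at most $R$, and the basis vectors of $Y$ have rational coordinates of height at most $R$ in the basis of $X$. We regard $Y$ as a subset of $X$, but it keeps its own metric.

The dependence on the dimension matters to us. Given $D\ge2$ and $Q\ge2$, we write $Q^*$ for a quantity that depends only on $Q,D,m$, may change from one occurrence to the next, and satisfies
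\[
Q^*\le Q^{\exp(D^{O(1)})}.
\]
For example, in dimension at most $2D$, a $Q$-subnilmanifold of a $Q$-subnilmanifold of $X$ is a $Q^*$-subnilmanifold of $X$.

The next statement collects three results of Green and Tao \cite[Lemma A.4, Proposition A.10 and Theorem 2.9]{GT}. The dependence on the dimension was worked out by Tao and Ter\"av\"ainen \cite[Appendix A]{TT}; for the first two parts see also Leng \cite[Appendix B]{Leng}.

\begin{theorem}\label{thm:GT}
Let $X=G/\Gamma$ have dimension at most $2D$ and complexity at most $Q$.
\begin{enumerate}[\upshape(i)]
\item At most $Q^*$ elements $\gamma\in\Gamma$ satisfy $d_G(\gamma,1)\le3$.
\item If $\chi$ is a horizontal character with $0<|\chi|\le Q$, then $X_\chi:=\ker\chi/(\Gamma\cap\ker\chi)$ has a Mal'cev basis making it a $Q^*$-subnilmanifold of $X$.
\item Let $g:\Z\to G$ be a polynomial sequence, and suppose that for some $N$ and $F$ we have
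\[
\Big|\E_{n\in[N]}F(g(n)\Gamma)-\int F\ud\mu_X\Big|>\norm F_\Lip/Q.
\]
Then there is a horizontal character with $0<|\chi|\le Q^*$ such that, writing $\chi(g(n))=\sum_j\alpha_j\binom nj$, each $\alpha_j$ with $j\ge1$ is within $Q^*/N^j$ of an integer.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:orbit}
A map $\theta:\F_p^k\to X$ is a \emph{polynomial orbit} if $\theta(n\bmod p)=g(n)\Gamma$ for all $n\in\Z^k$, where
\begin{equation}\label{eq:poly}
\log g(n)=\sum_{1\le|a|\le m}n^a\xi_a,\qquad\xi_a\in\log G_{(|a|)}.
\end{equation}
A \emph{$Q$-nilsequence} is a function $F\circ\theta$, where $\theta:\F_p\to X$ is a polynomial orbit, $X$ has dimension and complexity at most $Q$, and $F:X\to[-1,1]$ has Lipschitz constant at most $Q$.
\end{definition}

The maps \eqref{eq:poly} are the polynomial sequences with $g(0)=1$. They form a group under pointwise multiplication, by the Baker--Campbell--Hausdorff formula. Precomposing a polynomial orbit with a linear map gives a polynomial orbit, so the notion makes sense on any finite vector space over $\F_p$.

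\begin{theorem}[{Manners \cite[Theorem 1.1.2]{Manners}}]\label{thm:inverse}
For $0<\eta\le1/2$ there is $R(\eta)\le\exp\exp\exp(\eta^{-O(1)})$ such that the following holds for primes $p>R(\eta)$. If $f:\F_p\to[-1,1]$ has Gowers norm $\norm f_{U^{m+1}}\ge\eta$, then $|\ip f\varphi|>1/R(\eta)$ for some $R(\eta)$-nilsequence $\varphi$.
\end{theorem}

Manners obtains dimension $\eta^{-O(1)}$ and doubly exponential bounds for the other parameters. As in \cite{TT}, we use his theorem with the conventions of \cite{GT}, and we have left an exponential to spare. We have also made two normalizations. We take $F$ to be real, by passing to its real or imaginary part. We arrange that $g(0)=1$ by writing $g(0)=g_0\gamma_0$ with $\norm{\psi(g_0)}_\infty\le1$ and $\gamma_0\in\Gamma$, and replacing $g$ and $F$ by $g_0^{-1}g\gamma_0^{-1}$ and $F(g_0\,\cdot)$. If the complexity is $Q$, this multiplies the Lipschitz constant by at most $Q^*$, by \eqref{eq:lip} applied to conjugation by $g_0$.

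\subsection{Obstructions to equidistribution}
For orbits of prime period, the approximate obstruction in Theorem \ref{thm:GT}(iii) becomes exact. This phenomenon was exploited in \cite{CS2,Leng2}. We prove the two statements that we need.

\begin{lemma}\label{lem:obstruction}
Let $X$ have dimension at most $2D$ and complexity at most $Q$, and let $\theta:\F_p^k\to X$ be a polynomial orbit, with $p>Q^*$. Suppose that $|\E_uF(\theta(u))-\int F\ud\mu_X|>\norm F_\Lip/Q$ for some $F$. Then there is a horizontal character with $0<|\chi|\le Q^*$ such that $\chi\circ\theta$ vanishes identically in $\T$.
\end{lemma}

\begin{proof}
Normalize so that $\norm F_\Lip=1$, and put
\[
e(u)=\Big|\E_{t\in\F_p}F(\theta(tu))-\int F\ud\mu_X\Big|\le2.
\]
Then $\E_ue(u)\ge1/Q-2/p\ge1/(2Q)$, so $e(u)>1/(4Q)$ for a proportion at least $1/(8Q)$ of the points $u$. Fix such a $u$ and a lift $n\in\Z^k$, and let $g$ be as in Definition \ref{def:orbit}. Theorem \ref{thm:GT}(iii) applies to $t\mapsto g(tn)$ whenever $N$ is a multiple of $p$. One character $\chi$ serves for infinitely many $N$, and for this character all the $\alpha_j$ are integers. Thus $\chi(\theta(u))=0$. There are at most $Q^*$ possible characters, so a single $\chi$ satisfies $\chi(\theta(u))=0$ for a proportion at least $1/Q^*$ of all $u$.

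The real polynomial $P=\chi\circ g$ has degree at most $m$, vanishes at $0$, and is $p\Z^k$-periodic modulo $1$. We claim that $pP$ is integer-valued. Fix $n$ and write $P(tn)=\sum_{j=1}^m\beta_j\binom tj$. Comparing the $(j-1)$th differences at $t=0$ and $t=p$ gives $\sum_{l\ge j}\beta_l\binom p{l-j+1}\in\Z$. As $p>m$, each of these binomial coefficients is divisible by $p$, so downward induction on $j$ gives $p\beta_j\in\Z$. Since $P(n)=\beta_1$, the claim follows.

Consequently $m!\,pP$ has integer coefficients, and its reduction modulo $p$ vanishes at $u$ exactly when $\chi(\theta(u))=0$. A non-zero polynomial of degree at most $m$ vanishes on a proportion at most $m/p$ of $\F_p^k$. For $p>mQ^*$ the reduction is therefore zero.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\theta:\F_p^k\to X$ be a polynomial orbit, and let $\chi\ne0$ be a horizontal character with $\chi\circ\theta=0$. If $p>\max(m,|\chi|)$, then $\theta$ is a polynomial orbit in $X_\chi$.
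\end{lemma}

\begin{proof}
Let $j$ be maximal such that $\chi$ is non-zero on $G_{(j)}$, and choose a basis vector $e_l\in\log G_{(j)}$ with $b:=\chi(\exp e_l)\ne0$. The polynomial $\chi\circ g$ is integer-valued, has degree at most $j$, and has no constant term. Choose an integer $q\equiv1\pmod p$ divisible by $m!\,b$. Then $P(n)=\chi(g(qn))/b$ has integer coefficients. The map
\[
g'(n)=g(qn)\exp(-P(n)e_l)
\]
has the form \eqref{eq:poly} and takes values in $\ker\chi$, so its coefficients $\xi_a$ lie in $\log\ker\chi$. Finally, $g'(n)\Gamma=g(qn)\Gamma=\theta(n\bmod p)$.
\end{proof}

\section{A smoothing kernel on the space of solutions}\label{sec:kernel}

In this section $V$ is a subspace of $\F_p^m$ on which no coordinate vanishes identically. Our aim is the following result.

\begin{proposition}\label{prop:kernel}
For $Q\ge2$ there is $M=M(Q)\le\exp\exp(Q^{O(1)})$ such that the following holds for $p>M$. Let $\theta:\F_p\to X_0$ be a polynomial orbit in a nilmanifold of dimension and complexity at most $Q$. Then there is a symmetric function $K:V\times V\to[0,M]$ with these properties.
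\begin{enumerate}[\upshape(i)]
\item For every $x\in V$ we have $|\E_{y\in V}K(x,y)-1|\le1/Q$.
\item If $K(x,y)>0$, then $d_{X_0}(\theta(x_i),\theta(y_i))\le1/Q$ for all $i\in[m]$.
\item For every $i\in[m]$ and every $h:\F_p\to[0,1]$, there is an $M$-nilsequence $h^\circ:\F_p\to[0,1]$ such that
\[
\big|\E_{y\in V}K(x,y)h(y_i)-h^\circ(x_i)\big|\le2/Q\qquad\text{for every }x\in V.
\]
\end{enumerate}
\end{proposition}

It is essential that $h$ in (iii) is arbitrary, since we shall apply it to functions far more complex than $\theta$. A related weight, concentrated near the constant progressions, appears in the proof of Szemer\'edi's theorem in \cite{GTreg}.

We obtain (iii) from a second moment computation on the spaces
\[
V_i=\{(x,y)\in V\times V:x_i=y_i\}.
\]
The next lemma provides equidistribution on all of these spaces at once. Its proof is a descent on the dimension, as in the factorization theorem of \cite{GT}.

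\begin{lemma}\label{lem:joint}
Let $D\ge2$ and $A\ge1$. There is $R_0\le D^{(2A)^{D^{O(1)}}}$ such that the following holds for $p>R_0$. Let $\Theta:V\to X$ be a polynomial orbit, where $X$ has dimension and complexity at most $D$. Then there are $R\in[D,R_0]$, an $R$-subnilmanifold $Y=G'/\Gamma'$ of $X$, and $R$-subnilmanifolds $Z_i=H_i/\Lambda_i$ of $Y\times Y$, such that for all $i\in[m]$:
\begin{enumerate}[\upshape(a)]
\item $\Theta$ is a polynomial orbit in $Y$, and $\Theta_i(x,y):=(\Theta(x),\Theta(y))$ is a polynomial orbit $V_i\to Z_i$;
\item $H_i$ contains the diagonal $\{(g,g):g\in G'\}$;
\item for every Lipschitz function $F$ on $Y\times Y$,
\[
\Big|\E_{(x,y)\in V_i}F(\Theta_i(x,y))-\int F\ud\mu_{Z_i}\Big|\le R^{-A}\norm F_\Lip.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $R=D$, $Y=X$ and $Z_i=Y\times Y$, so that (a) and (b) hold. Suppose that at some stage (a) and (b) hold but (c) fails for some $i$ and $F$. By \eqref{eq:lip}, the restriction of $F$ to $Z_i$ has Lipschitz norm at most $2DR\norm F_\Lip$. Lemma \ref{lem:obstruction}, with $Q=2DR^{A+1}$, gives a horizontal character $\chi$ of $Z_i$ with $0<|\chi|\le(R^A)^*$ and $\chi\circ\Theta_i=0$. There are two cases.

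If $\chi$ vanishes on the diagonal, replace $Z_i$ by $(Z_i)_\chi$. This preserves (b), and it preserves (a) by Lemma \ref{lem:descent}.

Otherwise $\chi'(g)=\chi(g,g)$ is a non-zero horizontal character of $Y$. By Cramer's rule, for each basis vector $e$ of $Y$ the vector $(e,e)$ has coordinates of size at most $R^*$ in the basis of $Z_i$. Hence $|\chi'|\le(R^A)^*$. Since $(x,x)\in V_i$ for every $x\in V$, we have $\chi'\circ\Theta=0$. Replace $Y$ by $Y_{\chi'}$, and replace every $Z_j$ by $Y_{\chi'}\times Y_{\chi'}$. Again (b) holds, and (a) holds by Lemma \ref{lem:descent}.

In both cases, Theorem \ref{thm:GT}(ii) lets us continue with $R$ replaced by $R^{A\exp(D^{O(1)})}$. The second case lowers $\dim Y$, so it occurs at most $D$ times. The first case occurs at most $mD$ times in succession, because $\dim Y\le\dim Z_i\le2\dim Y$. The process therefore stops within $(D+1)(mD+1)$ steps. This bounds $R$, and all the lower bounds required of $p$, by a number $R_0$ of the stated size.
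\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Put $D=mQ$. We first define a kernel on any nilmanifold $Y=G'/\Gamma'$ of dimension at most $D$ and complexity at most $R$, where $R\ge D$. Let
\[
\rho=R^{-3},\qquad\beta(u)=\max\big(0,\rho-d_{G'}(u,1)\big),\qquad I=\int_{G'}\beta(u)\ud u.
\]
Considering the cube $\norm{\psi(u)}_\infty\le\rho/2$ shows that $I\ge\rho^{D+1}/2$. Define
\[
k(g\Gamma',g'\Gamma')=I^{-1}\sum_{\gamma\in\Gamma'}\beta(g'\gamma g^{-1}).
\]
This function is symmetric, since $\beta(u^{-1})=\beta(u)$, and $k(z,w)>0$ implies $d_Y(z,w)<\rho$. Unfolding the sum gives
\begin{equation}\label{eq:unfold}
\int_Yk(z,w)F(w)\ud\mu_Y(w)=I^{-1}\int_{G'}\beta(u)F(uz)\ud u
\end{equation}
for continuous $F$. In particular $k(z,\cdot)$ has integral $1$.

If $g$ and $g'$ are taken in the unit cube, then only elements with $d_{G'}(\gamma,1)\le3$ contribute to the sum. So by Theorem \ref{thm:GT}(i) it has at most $R^*$ non-zero terms, whichever representatives are used. Each term is a $1$-Lipschitz function of $g'$, by right invariance. Hence
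\begin{equation}\label{eq:klip}
\norm{k(z,\cdot)}_\Lip\le R^B\qquad\text{for all }z\in Y,
\end{equation}
where $B=\exp(D^{O(1)})$ depends only on $D$ and $m$.

Now apply Lemma \ref{lem:joint} with $A=2B+4$, $X=X_0^m$ and $\Theta(x)=(\theta(x_1),\ldots,\theta(x_m))$. With the resulting $R$ and $Y$, set
\[
K(x,y)=k(\Theta(x),\Theta(y)),\qquad M=R_0^B.
\]
Then $K\le M\le\exp\exp(Q^{O(1)})$. The first marginal of $\mu_{Z_i}$ is $G'$-invariant by (b), so it equals $\mu_Y$. Property (i) thus follows from (c) and \eqref{eq:klip}, applied to $(w,w')\mapsto k(\Theta(x),w)$. Property (ii) holds because each coordinate map $Y\to X_0$ is $DR$-Lipschitz by \eqref{eq:lip}, and $DR\rho\le1/Q$.

To prove (iii), fix $i$ and let $N=\{n\in G':(1,n)\in H_i\}$. This is a connected rational subgroup of $G'$, since its Lie algebra is obtained by intersecting two rational subalgebras. By (b) it is normal, and $H_i=\{(g,ng):g\in G',\,n\in N\}$. Thus $Z_i=\{(w,w'):w'\in Nw\}$. Each orbit $Nw$ is compact and carries a unique $N$-invariant probability measure $\sigma_w$, and each $u\in G'$ maps $\sigma_w$ to $\sigma_{uw}$. Choosing $w$ according to $\mu_Y$ and then $w'$ according to $\sigma_w$ therefore gives an $H_i$-invariant probability measure on $Z_i$, which must be $\mu_{Z_i}$.

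Let $x,x'\in V$ satisfy $x_i=x_i'$, and put $z=\Theta(x)$. By (a) we have $\Theta(x')=nz$ for some $n\in N$. Let
\[
F=k(z,\cdot)-k(nz,\cdot),\qquad F^\sharp(w)=\int F\ud\sigma_w.
\]
The function $F^\sharp$ is continuous and $N$-invariant. Since $unz=(unu^{-1})uz$ and $N$ is normal, \eqref{eq:unfold} gives
\[
\int F(w)F(w')\ud\mu_{Z_i}=\int FF^\sharp\ud\mu_Y
=I^{-1}\int\beta(u)\big(F^\sharp(uz)-F^\sharp(unz)\big)\ud u=0.
\]
The function $F(w)F(w')$ has Lipschitz norm at most $4R^{2B}$. So by the Cauchy--Schwarz inequality and (c), for any $h:\F_p\to[0,1]$,
\begin{align*}
\big|\E_{y\in V}F(\Theta(y))h(y_i)\big|^2
&\le\E_{t\in\F_p}\big(\E_{y\in V:\,y_i=t}F(\Theta(y))\big)^2\\
&=\E_{(y,y')\in V_i}F(\Theta(y))F(\Theta(y'))\le4R^{2B-A}\le Q^{-2}.
\end{align*}
In other words,
\begin{equation}\label{eq:marginal}
\big|\E_yK(x,y)h(y_i)-\E_yK(x',y)h(y_i)\big|\le1/Q\qquad\text{whenever }x_i=x_i'.
\end{equation}

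Choose $v\in V$ with $v_i=1$, and define
\[
h^\circ(t)=\min\big(1,\ \E_y\,k(\Theta(tv),\Theta(y))h(y_i)\big).
\]
The map $t\mapsto\Theta(tv)$ is a polynomial orbit in $Y$, so $h^\circ$ is an $M$-nilsequence by \eqref{eq:klip} and the symmetry of $k$. By (i), taking the minimum changes the value by at most $1/Q$. Now \eqref{eq:marginal} with $x'=x_iv$ gives (iii).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Prime fields}
Call a partition $\cP$ of $\F_p$ \emph{$(Q,\kappa)$-structured} if there are a polynomial orbit $\theta$ in a nilmanifold of dimension and complexity at most $Q$, and a set $W\subset\F_p$ of size at most $\kappa p$, such that $t$ and $t'$ lie in the same cell whenever $t\notin W$ and $d(\theta(t),\theta(t'))\le1/Q$. We need a weak regularity lemma in the style of Frieze and Kannan \cite{FK}.

\begin{lemma}\label{lem:weak}
Let $A_1,\ldots,A_m\subset\F_p$, let $\cP$ be $(Q,\kappa)$-structured, and let $R\ge Q\ge2$. Then $\cP$ has a $(16mR^5,\kappa+1/R)$-structured refinement $\cP'$ such that
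\[
|\ip{1_{A_i}-\E(1_{A_i}|\cP')}{\varphi}|\le1/R
\]
for every $i\in[m]$ and every $R$-nilsequence $\varphi$.
\end{lemma}

\begin{proof}
Put $J=4mR^2$ and $\omega=1/(2JR)$, and start with $\cP'=\cP$. Suppose that the inequality fails for some $i$ and $\varphi$. By averaging, there is $\tau\in[0,1)$ such that $2R\varphi(t)+\tau$ is within $\omega$ of an integer for at most $2\omega p$ values of $t$. Add these values to $W$, and refine $\cP'$ by the level sets of $\lfloor2R\varphi+\tau\rfloor$.

The function $\varphi$ varies by at most $1/(2R)$ on each new cell. So the change in $\E(1_{A_i}|\cP')$ has inner product at least $1/(2R)$ in absolute value with $\varphi$, and hence has $L^2$ norm at least $1/(2R)$. By Pythagoras's theorem, the quantity $\sum_i\norm{\E(1_{A_i}|\cP')}_2^2\in[0,m]$ increases by at least $1/(4R^2)$. There are therefore at most $J$ steps, and $W$ gains at most $p/R$ elements.

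Take the product of $\theta$ with the orbits underlying all the nilsequences used. It lies in a nilmanifold of dimension at most $(J+1)R$ and complexity at most $R$. If its values at $t$ and $t'$ are within $1/(4JR^3)=1/(16mR^5)$, then $|2R\varphi(t)-2R\varphi(t')|\le\omega$ for each $\varphi$ used. If also $t\notin W$, then $t$ and $t'$ lie in the same cell of $\cP'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
The case $m=1$ is trivial. If $x_j=\lambda x_i$ on $V$ for some $j\ne i$ and $\lambda\in\F_p$, we replace $A_i$ by $\{a\in A_i:\lambda a\in A_j\}$, discard the $j$th coordinate and use induction on $m$. So we may assume that $m\ge2$ and that the coordinates are pairwise linearly independent on $V$. For functions bounded by $1$ we then have the generalized von Neumann inequality
\begin{equation}\label{eq:gvn}
|S_V(f_1,\ldots,f_m)|\le\norm{f_i}_{U^{m-1}}\le\norm{f_i}_{U^{m+1}}\qquad(i\in[m]).
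\end{equation}
To recall its proof, choose for each $j\ne i$ a vector $v^{(j)}\in V$ with $j$th coordinate $0$ and $i$th coordinate $1$, substitute $x+\sum_{j\ne i}t_jv^{(j)}$ for $x$, and apply Cauchy--Schwarz once in each $t_j$.

\smallskip\noindent\emph{Parameters.}
Let $c=1/(16m)$, $T=\lfloor2mc^{-2}\log(1/\epsilon)\rfloor+1$ and $Q_0=100m/\epsilon$. Using the functions in Proposition \ref{prop:kernel} and Theorem \ref{thm:inverse}, define
\begin{gather*}
M_j=M(Q_j),\qquad\eta_j=\frac{(c\epsilon)^m}{8mM_j},\\
R_j=\max\big(Q_j,\,1/\eta_j,\,R(\eta_j)\big),\qquad Q_{j+1}=16mR_j^5,
\end{gather*}
and put $\delta=Q_T^{-m-1}$. Each $Q_{j+1}$ is bounded by $O(1)$ iterated exponentials of $Q_j$, so $1/\delta\le\tow(C_m\log(1/\epsilon))$. Suppose that $S_V(A_1,\ldots,A_m)\le\delta$. If $p\le Q_T$, then $\delta|V|<1$ and there are no solutions to remove. So assume that $p>Q_T$.

Let $\Sigma$ be a maximal subset of $V\cap\prod_iA_i$ in which any two elements differ in every coordinate, and write $|\Sigma|=\alpha p$. If $\alpha\le\epsilon$, then by maximality we can take $E_i=\{x_i:x\in\Sigma\}$. We assume that $\alpha>\epsilon$ and derive a contradiction. Shrinking the sets, we may suppose that $A_i=\{x_i:x\in\Sigma\}$, so that each $A_i$ has density $\alpha$.

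\smallskip\noindent\emph{Two partitions with nearly the same entropy.}
Let $\cP_0$ be the trivial partition, and obtain $\cP_{j+1}$ from $\cP_j$ by Lemma \ref{lem:weak} with $R=R_j$. Since $\sum_j1/R_j\le2/Q_0\le c\epsilon$, each $\cP_j$ is $(Q_j,c\epsilon)$-structured. Put $f_{i,j}=\E(1_{A_i}|\cP_j)$ and
\[
\mathcal E_j=\sum_{i\in[m]}\E\Big(\frac{f_{i,j}}\alpha\log\frac{f_{i,j}}\alpha\Big)\in[0,m\log(1/\epsilon)],
\]
with $0\log0=0$. This is the potential used in \cite{Fox}. As in \cite{MS1}, we combine it with Pinsker's inequality, which gives
\[
\mathcal E_{j+1}-\mathcal E_j=\sum_i\E\Big(\frac{f_{i,j+1}}\alpha\log\frac{f_{i,j+1}}{f_{i,j}}\Big)\ge\frac1{2\alpha^2}\sum_i\norm{f_{i,j+1}-f_{i,j}}_1^2.
\]
For some $j<T$ the left side is at most $c^2/2$. Fix this $j$, and write $f_i=f_{i,j}$, $f_i'=f_{i,j+1}$, $Q=Q_j$ and $M=M_j$. Then
\begin{equation}\label{eq:close}
\norm{f_i'-f_i}_1\le c\alpha\qquad(i\in[m]).
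\end{equation}
By Theorem \ref{thm:inverse} we have $\norm{1_{A_i}-f_i'}_{U^{m+1}}\le\eta_j$. Hence, by \eqref{eq:gvn} and multilinearity,
\begin{equation}\label{eq:few}
S_V(f_1',\ldots,f_m')\le\delta+m\eta_j\le2m\eta_j\le\frac{(c\alpha)^m}{4M}.
\end{equation}

Let $\theta$ and $W$ witness that $\cP_j$ is structured, and let $K$ be the kernel that Proposition \ref{prop:kernel} associates with $\theta$. Let $b_i$ be the indicator function of $\{f_i'<c\alpha\}$, and let $b_i^\circ$ be given by part (iii) of that proposition for the $i$th coordinate. We estimate $\sum_i\ip{1_{A_i}}{b_i^\circ}$ in two ways.

\smallskip\noindent\emph{The lower bound.}
For every $y\in V$ we have
\[
1\le\sum_ib_i(y_i)+(c\alpha)^{-m}\prod_if_i'(y_i).
\]
Multiply by $K(x,y)$ and average over $y$. Using (i), (iii), the bound $K\le M$ and \eqref{eq:few}, we get
\[
1-\frac1Q\le\sum_ib_i^\circ(x_i)+\frac{2m}Q+\frac14.
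\]
Thus $\sum_ib_i^\circ(x_i)\ge1/2$ for every $x\in V$. Summing over $x\in\Sigma$ gives
\begin{equation}\label{eq:lower}
\sum_i\ip{1_{A_i}}{b_i^\circ}\ge\alpha/2.
\end{equation}

\smallskip\noindent\emph{The upper bound.}
Since $M\le R_j$, the function $b_i^\circ$ is an $R_j$-nilsequence. So the choice of $\cP_{j+1}$ and \eqref{eq:close} give
\[
\ip{1_{A_i}}{b_i^\circ}\le\ip{f_i'}{b_i^\circ}+c\alpha\le\ip{f_i}{b_i^\circ}+2c\alpha.
\]
If $y_i\notin W$ and $K(x,y)>0$, then $f_i(x_i)=f_i(y_i)$ by (ii). Hence, by (i) and the symmetry of $K$, every $y\in V$ satisfies
\[
\E_xf_i(x_i)K(x,y)\le f_i(y_i)+1_W(y_i)+1/Q.
\]
Together with (iii) and the inequality $3/Q\le c\alpha$, this yields
\[
\ip{f_i}{b_i^\circ}\le\E_{x,y}f_i(x_i)K(x,y)b_i(y_i)+\frac2Q\le\ip{f_i}{b_i}+2c\alpha.
\]
Finally, $\ip{f_i}{b_i}\le\ip{f_i'}{b_i}+c\alpha\le2c\alpha$, by \eqref{eq:close} and the definition of $b_i$. Altogether
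\[
\sum_i\ip{1_{A_i}}{b_i^\circ}\le6mc\alpha=3\alpha/8,
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\subsection{The circle}
The discretization in \cite{CS} would transfer Theorem \ref{thm:prime} to $\T$ with an unspecified dependence on $L$. We use an averaging argument that makes the dependence explicit.

\begin{proof}[Proof of Theorem \ref{thm:circle}]
If the projection of $H$ to some coordinate is finite, it suffices to delete that finite set. So assume that every projection is onto $\T$. The group $N_i=\{x\in H:x_i=0\}$ is the kernel of an integer matrix with $m$ columns and entries bounded by $\ell$. By the Smith normal form, its identity component $N_i^0$ has index at most $\kappa:=m!\,\ell^m$. Put $\epsilon'=\epsilon/(2m\kappa)$, let $\delta'$ be the threshold in Theorem \ref{thm:prime} for $\epsilon'$, and let $\delta=\epsilon'\delta'$. Then $1/\delta\le\tow(C_m\log(\ell/\epsilon))$. Suppose that $S_H(A_1,\ldots,A_m)\le\delta$.

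For a prime $p$, identify $\F_p$ with $\frac1p\Z/\Z$, and let $V=H\cap\F_p^m$. For large $p$, no coordinate vanishes identically on $V$. For $h\in H$ put $A_i(h)=\{a\in\F_p:h_i+a\in A_i\}$. The mean over $h$ of $S_V(A_1(h),\ldots,A_m(h))$ is at most $\delta$, so this quantity exceeds $\delta'$ on a set of measure at most $\epsilon'$. On that set let $E_i(h)=\F_p$. For all other $h$, let the sets $E_i(h)$ be given by Theorem \ref{thm:prime}. We choose them to depend only on $(A_1(h),\ldots,A_m(h))$, so that they are measurable in $h$. Define
\[
e_{i,p}(x)=\PP_{v\in V}\big(v_i\in E_i(x-v)\big)\qquad(x\in H).
\]
This function is invariant under $V\cap N_i$, and its integral is at most $2\epsilon'$. If $x\in H\cap\prod_iA_i$, then every $v\in V$ lies in $\prod_iA_i(x-v)$, and so $\sum_ie_{i,p}(x)\ge1$.

Let $p\to\infty$ along a subsequence on which each $e_{i,p}$ converges weakly in $L^2(H)$, say to $e_i\ge0$. Then $\int e_i\ud\mu_H\le2\epsilon'$, and $\sum_ie_i\ge1$ almost everywhere on $H\cap\prod_iA_i$. Each point of the torus $N_i^0$ is a limit of points $n_p\in N_i^0$ with $pn_p=0$. Since translation is strongly continuous on $L^2(H)$, it follows that $e_i$ is $N_i^0$-invariant.

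The average of $e_i$ over $x+N_i$ agrees almost everywhere with $\bar e_i(x_i)$, for some Borel function $\bar e_i$ on $\T$. By the invariance, $e_i(x)\le\kappa\bar e_i(x_i)$ almost everywhere. The sets $E_i=\{\bar e_i\ge1/(m\kappa)\}$ therefore have measure at most $2m\kappa\epsilon'=\epsilon$, and $S_H(A_1\setminus E_1,\ldots,A_m\setminus E_m)=0$. By \cite[Proposition 1.3]{CS}, sets with $S_H=0$ can be made $H$-free by deleting null sets, and this completes the proof.
\end{proof}

\subsection{Compact groups}
Earlier proofs construct a hypergraph from the matrix of the system. We instead take the kernels of the coordinate projections as vertex classes, which is an abstract form of Solymosi's construction for corners \cite{Solymosi}. The return from the hypergraph to the group is by averaging, as in \cite{KSV1,Szegedy,CSV}.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Put $\epsilon'=\epsilon/(4m)$, $\Delta=\Delta_m(\epsilon')$ and $\delta=\epsilon'\Delta/2$, so that $S_H(A_1,\ldots,A_m)\le\delta$. Choose compact sets $A_i'\subset A_i$ and open sets $U_i\supset A_i'$ with $\mu_{G_i}(A_i\setminus A_i')\le\epsilon/2$ and $\mu_{G_i}(U_i\setminus A_i')\le\delta/m$. The projection $\pi_i:H\to G_i$ preserves Haar measure, so $S_H(U_1,\ldots,U_m)\le2\delta$.

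Let $N_i=\ker\pi_i$ and $N=N_1\times\cdots\times N_m$, and for $n\in N$ put $w(n)=n_1\cdots n_m\in H$. The continuous map
\[
\phi_i:H\times N\to G_i,\qquad\phi_i(h,n)=\pi_i(hw(n)),
\]
does not depend on $n_i$. By compactness there is a finite union $B_i$ of open boxes in $H\times N_1\times\cdots\times N_m$, none of which restricts $n_i$, with
\[
\phi_i^{-1}(A_i')\subset B_i\subset\phi_i^{-1}(U_i).
\]
The sides of all these boxes generate finite Borel partitions of $H,N_1,\ldots,N_m$. We regard the cells of $N_j$ as the points of a finite probability space. Each section $B_i(h)\subset N$ is then an $i$-cylinder, and it depends only on the cell containing $h$. Moreover,
\[
\int_H\mu_N\Big(\bigcap_iB_i(h)\Big)\ud\mu_H(h)\le S_H(U_1,\ldots,U_m)\le2\delta.
\]
On each cell of $H$ where the integrand is less than $\Delta$, choose $i$-cylinders $R_i(h)$ of measure at most $\epsilon'$ that together cover $\bigcap_iB_i(h)$. On the other cells, which have total measure at most $\epsilon'$, put $R_i(h)=N$. Define
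\[
e_i(x)=\mu_N\big\{n\in N:n\in R_i\big(xw(n)^{-1}\big)\big\}\qquad(x\in H).
\]
By Fubini's theorem for Radon products \cite[Section 7.4]{Folland}, $e_i$ is Borel and
\[
\int_He_i\ud\mu_H=\int_H\mu_N(R_i(h))\ud\mu_H(h)\le2\epsilon'.
\]
If $x\in H\cap\prod_iA_i'$, then $(xw(n)^{-1},n)\in\bigcap_iB_i$ for every $n$. Hence
\begin{equation}\label{eq:cover}
\sum_ie_i(x)\ge1\qquad\text{for all }x\in H\cap\prod_iA_i'.
\end{equation}

We claim that $e_i(x)$ depends only on $x_i$. Fix $u\in N_i$. Given $n\in N$, let $a=n_{i+1}\cdots n_m$, and let $n'$ be obtained from $n$ by replacing $n_i$ with $n_iaua^{-1}$. As $N_i$ is normal in $H$, the map $n\mapsto n'$ is a measure-preserving homeomorphism of $N$. We have $w(n')=w(n)u$, so $xu\,w(n')^{-1}=xw(n)^{-1}$. Also $n$ and $n'$ belong to the same $i$-cylinders. Therefore $e_i(xu)=e_i(x)$, as claimed.

By Markov's inequality and regularity, $\{e_i<1/m\}$ contains a $\sigma$-compact set $F_i$ of measure at least $1-2m\epsilon'=1-\epsilon/2$. The set
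\[
E_i=(A_i\setminus A_i')\cup\big(G_i\setminus\pi_i(F_i)\big)
\]
is then Borel and has measure at most $\epsilon$. If $x\in H\cap\prod_i(A_i\setminus E_i)$, the claim gives $e_i(x)<1/m$ for every $i$, contradicting \eqref{eq:cover}.
\end{proof}

\section{Remarks}\label{sec:remarks}

One might hope to combine the bound in Theorem \ref{thm:circle} with the uniformity in Theorem \ref{thm:compact}. Even on tori, doing so would amount to proving a tower-type bound for simplex removal. Given distinct primes $q=(q_1,\ldots,q_m)$, let $L_q$ be a matrix whose rows form a basis of the lattice $\{a\in\Z^m:a\cdot q=0\}$. By duality,
\[
\ker_{\T^n}L_q=\{(q_1t,\ldots,q_mt):t\in\T^n\}.
\]

\begin{proposition}\label{prop:sharp}
Let $m\ge2$ and $\epsilon,\delta\in(0,1)$. Suppose that the removal statement of Theorem \ref{thm:CS} holds with these parameters either on $\T$ for every $L_q$, or on every $\T^n$ for one $L_q$. Then $\delta\le\Delta_m(m\epsilon)$.
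\end{proposition}

\begin{proof}
Let $B_i\subset\Omega$ be $i$-cylinders with $\PP(\bigcap_iB_i)<\delta$. The groups $N_j=\{t\in\T^n:q_jt=0\}$ have orders $q_j^n$, and their sum is direct. Under either hypothesis we can make all of them arbitrarily large. So we can choose surjections $\omega_j:N_j\to\Omega_j$ that carry the uniform measures to a product measure $\PP'$ as close to $\PP$ as we like. In particular we may assume that $\PP'(\bigcap_iB_i)<\delta$.

Fix a Borel fundamental domain $F$ for $\bigoplus_jN_j$. For $t=f+n_1+\cdots+n_m$, with $f\in F$ and $n_j\in N_j$, put $\omega(t)=(\omega_j(n_j))_j$. The set $\omega^{-1}(B_i)$ is $N_i$-invariant, so it equals $\{t:q_it\in A_i\}$ for some Borel set $A_i$. With $H=\ker_{\T^n}L_q$ we have $S_H(A_1,\ldots,A_m)=\PP'(\bigcap_iB_i)<\delta$, and the hypothesis provides sets $E_i$.

For $z\in\Omega$, let $e_i(z)$ be the probability that $q_it\in E_i$, given that $\omega(t)=z$. This function does not depend on $z_i$, its $\PP'$-mean is at most $\epsilon$, and $\sum_ie_i\ge1$ on $\bigcap_iB_i$. Thus the $i$-cylinders $R_i=\{e_i\ge1/m\}$ cover $\bigcap_iB_i$ and satisfy $\PP'(R_i)\le m\epsilon$. As $\PP'\to\PP$, some tuple $(R_1,\ldots,R_m)$ occurs infinitely often, and this tuple has $\PP(R_i)\le m\epsilon$ for all $i$.
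\end{proof}

The best threshold in Theorem \ref{thm:compact} therefore lies between $\frac\epsilon{8m}\Delta_m(\frac\epsilon{4m})$ and $\Delta_m(m\epsilon)$. On the circle, the difficulty comes from disconnected kernels. The matrix enters the proof of Theorem \ref{thm:circle} only through the indices $[N_i:N_i^0]$, so when every $N_i$ is connected the height is $C_m\log(1/\epsilon)$, whatever the size of the coefficients.

Theorem \ref{thm:prime} also gives a tower-type bound in the integers, where the removal lemma for systems was conjectured in \cite{Green} and proved in \cite{KSV2,Shapira}. Let $L$ be as in Theorem \ref{thm:circle}, and suppose that $A_1,\ldots,A_m\subset[N]$ contain at most $N^{m-r}/\tow(C_m\log(\ell/\epsilon))$ solutions to $Lx=0$. Then all solutions can be destroyed by deleting at most $\epsilon N$ elements from each set. To see this, take a prime $p\in(m\ell N,2m\ell N]$, so that solutions in $[N]^m$ modulo $p$ are integer solutions, and apply Theorem \ref{thm:prime} with $\epsilon/(2m\ell)$ in place of $\epsilon$.

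Theorem \ref{thm:compact} extends the Szemer\'edi-type theorems of \cite{CS,CSV}. If $G$ is any compact group, $H\le G^m$ is a closed subgroup containing the diagonal, and $A\subset G$ is a Borel set of measure at least $\alpha>0$, then $S_H(A,\ldots,A)\ge c(\alpha,m)>0$. Indeed, deleting $m$ sets of measure at most $\alpha/(2m)$ from $A$ always leaves a constant solution.

Finally, Theorems \ref{thm:circle} and \ref{thm:prime} bring all systems to the bound that \cite{Fox} gives for one equation, but they do not improve on that bound. We do not know whether a tower of bounded height suffices, even for $x_1+x_2=x_3$.

\end{document}
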